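\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\vol{\operatorname{vol}}
\def\tw{\operatorname{tw}}
\def\Im{\operatorname{Im}}
\newcommand{\saw}[1]{(\!(#1)\!)}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{conj}[dfn]{Conjecture}

\title{Triangulation complexity of hyperbolic Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

1.1. How many simplices are needed to triangulate a closed orientable hyperbolic manifold $M$? Let $\Delta(M)$ be the least number of top-dimensional simplices, where faces of one simplex may be glued to each other. For a surface the geometry gives the whole answer:
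$$
\Delta(M)=2+\operatorname{Area}(M)/\pi .
$$
In dimension 3 the volume still bounds $\Delta(M)$ from below. It cannot bound it from above, since Dehn filling produces infinitely many manifolds of bounded volume. The aim of this paper is to determine, up to a bounded factor, how many tetrahedra a Dehn filling costs.

\medskip
1.2. Let $N$ be a compact orientable 3-manifold whose interior is hyperbolic of finite volume, with boundary tori $\partial_1N,\dots,\partial_hN$. Fix a basis $v_j,w_j$ of each $H_1(\partial_jN)$.

\begin{dfn}
For a slope $\mu=pv_j+qw_j$ expand $|p/q|$ in a continued fraction $[a_0;a_1,\dots,a_n]$ and set $\|\mu\|=a_0+a_1+\dots+a_n$. If $q=0$, set $\|\mu\|=0$.
\end{dfn}

Up to a bounded error, $\|\mu\|$ is the number of triangles of the Farey tessellation between the basis and $\mu$. Hence a change of basis changes it by a bounded amount. Filling with layered solid tori \cite{JR}, which use one tetrahedron for each Farey triangle, gives
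$$
\Delta(N(\mu_1,\dots,\mu_h))\le \|\mu_1\|+\dots+\|\mu_h\|+C(N). \eqno(1)
$$
The problem is whether these triangulations are always optimal up to a bounded factor. We prove that they are.

\begin{thm}\label{t1}
There are a constant $C=C(N)$ and a finite set of slopes on $\partial N$ such that, whenever $\mu_1,\dots,\mu_h$ lie outside this set,
$$
C^{-1}\sum_{j=1}^h\|\mu_j\|\ \le\ \Delta(N(\mu_1,\dots,\mu_h))\ \le\ C\sum_{j=1}^h\|\mu_j\| .
$$
\end{thm}

For $h>1$ some slopes have to be excluded. For instance, if one component of the Whitehead link is filled trivially, then every $1/n$ filling of the other component gives $S^3$.

\medskip
1.3. For $h=1$ the excluded slopes can be absorbed in the constant.

\begin{cor}\label{c1}
Let $K\subset S^3$ be a hyperbolic knot. For all $p/q$, the complexity of the $p/q$ surgery on $K$ lies between two positive multiples, depending only on $K$, of $1+a_0+\dots+a_n$, where $|p/q|=[a_0;\dots,a_n]$.
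\end{cor}

The theorem can also be stated in terms of the geometry of the filled manifold. Fix a Margulis constant $\epsilon_0$ for $\H^3$, and call a primitive closed geodesic $\gamma$ {\em short} if its length is less than $\epsilon_0/2$. The boundary of its Margulis tube is a flat torus. Choose a basis of this torus made of two shortest independent curves, and set $\tw(\gamma)=\|\mu\|$, where $\mu$ is the meridian of the tube.

\begin{cor}\label{c2}
For each $V_0$ there is $C=C(V_0)$ such that every closed orientable hyperbolic 3-manifold $M$ of volume at most $V_0$ satisfies
$$
C^{-1}\Big(1+\sum_{\gamma\ \rm short}\tw(\gamma)\Big)\ \le\ \Delta(M)\ \le\ C\Big(1+\sum_{\gamma\ \rm short}\tw(\gamma)\Big).
$$
\end{cor}

1.4. As far as we know, lower bounds matching (1) were previously available only for special fillings.

Lackenby and Purcell computed $\Delta$ up to a bounded factor for elliptic and sol manifolds \cite{LP2}, which include the fillings of a solid torus. They also did so for hyperbolic manifolds that fibre over the circle with a fixed fibre \cite{LP1}. Their proofs use normal and almost normal surfaces.

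Cha \cite{Ch1,Ch2} used the Cheeger--Gromov bound \cite{CG} for the $L^2$ $\rho$-invariant to show that the complexity of the {\em integral} $n$-surgery on a knot grows linearly in $n$.

Jaco, Rubinstein, Spreer and Tillmann \cite{JRST} used the $\Z/2$ Thurston norm to bound the complexity of {\em even} fillings of a manifold with one boundary torus. Their bound is sharp up to an additive constant on certain infinite families.

For arbitrary slopes, the diameter bound of White \cite{Wh} gives a lower bound of order $\log(|p|+|q|)$. This can be exponentially smaller than $\|\mu\|$.

\medskip
1.5. Theorem \ref{t1} rests on two estimates with universal constants. The first sees the {\em number} of partial quotients. For a single tube it follows from White's theorem; see also \cite{Gu,AL}.

\begin{thm}\label{t2}
There is a universal constant $C$ with the following property. If a closed orientable hyperbolic 3-manifold $M$ contains pairwise disjoint embedded tubes of radii $R_1,\dots,R_h\ge2$ about closed geodesics, then
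$$
R_1+\dots+R_h\le C\,\Delta(M).
$$
\end{thm}

The second sees their {\em size}. It concerns the intersection pairing on 4-manifolds. Set $G=SO_0(3,1)\cong PSL(2,\C)$. Let $W$ be a compact oriented smooth 4-manifold, and let $V$ be a flat $G$-bundle over $W$ whose fibre is $\R^{3,1}$, with three positive squares. Denote by $\sigma(W;V)$ the signature of the cup product on $H^2(W,\partial W;V)$.

\begin{thm}\label{t3}
There is a universal constant $C$ such that, for all $W$ and $V$,
$$
|\sigma(W;V)-2\sigma(W)|\le C\,\Delta(\partial W).
$$
\end{thm}

For bundles with compact structure group this is an estimate of Cheeger--Gromov type. The point here is that the holonomy may be arbitrarily large.

\medskip
1.6. The plan of the proof of Theorem \ref{t2} is taken from Kapovich \cite{Ka}. He bounds the intersection pairing on a hyperbolic 4-manifold in purely topological terms. To do so he straightens the cycles, bounds what happens in the thick part by packing, and computes by hand in the Margulis tubes, where the rotational parts of the powers of a screw motion are decisive.

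In Theorem \ref{t2} we straighten a triangulation, control the boundary of each tube by area, and count intersections with the core inside the tube. The proof of Theorem \ref{t1} has a similar shape: we split the signature from Theorem \ref{t3} into a bounded contribution of the thick part and an explicit contribution of each tube. In both cases the topological bound is then read as a restriction on the tubes.

The flat bundles come from Thurston's Dehn filling space. The incomplete structure on $N$ with cone angle $2\pi m$ about the core has trivial holonomy along the meridian. So it defines a representation of the fundamental group of the filled manifold, and this holds for every integer $m$ up to a fixed multiple of the length of the slope. For this representation the tube contributes
$$
\pm8\sum_{k=1}^m\saw{k\theta}+O(1).
$$
Here $\saw{\cdot}$ is the sawtooth function and $2\pi\theta$ is, up to sign, a rational approximation to the rotation angle of the core. A suitable choice of $m$ makes a definite share of the large partial quotients of $\theta$ contribute with the same sign.

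\medskip
1.7. Our constants in Theorem \ref{t1} and Corollary \ref{c2} are not explicit, and they depend on $N$ and $V_0$. We have not been able to remove this dependence. The main difficulty is to open the cone angles at arbitrarily many tubes at once. Thus the following remains open.

\begin{conj}
For closed orientable hyperbolic 3-manifolds, $\Delta(M)$ is comparable to $\vol(M)+\sum_{\gamma\ \rm short}\tw(\gamma)$ with universal constants.
\end{conj}

1.8. Section 2 proves Theorem \ref{t2} and an estimate for sawtooth sums. The linear algebra there is related to arguments in \cite{Wh,AL}, and the estimate follows the method of Ostrowski \cite{Os}. Section 3 proves Theorem \ref{t3}, using a cochain version of Ranicki's algebraic Poincar\'e ads \cite{Ra} and a vanishing theorem of Bucher and Savini \cite{BS}. A proof of the latter is included in the Appendix. Section 4 proves Theorem \ref{t1} and Corollary \ref{c2}.

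\section{Geometry of Margulis tubes}

2.1. {\bf Notations.} The second barycentric subdivision of a triangulation is a simplicial complex. So, at the price of a factor $24^2$, we may work with simplicial triangulations. We set $\saw{x}=\{x\}-1/2$ for $x\notin\Z$ and $\saw{x}=0$ for $x\in\Z$.

\medskip
2.2. A straight triangle can cross a tube any number of times. The next lemma will show that the crossings which meet only two of its sides are harmless.

\begin{lem}\label{l1}
Let $A$ be a matrix with entries $0,\pm1$. Suppose that $n$ of its columns have three nonzero entries and that all others have at most two. Then $\ker A$ is spanned over $\Q$ by integer vectors whose entries have absolute value at most $3^{5n+3}$.
\end{lem}

\proof Form a graph whose vertices are the rows and whose edges are the columns with two nonzero entries. Choose a spanning tree in each component. After changing the signs of some rows, every tree column has the form $e_a-e_b$. The tree columns are independent. An integer vector $y$ whose entries sum to zero over each component is an integer combination of them, with coefficients at most $\|y\|_1$ in absolute value.

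Delete the tree columns and add up the rows of each component. Call the result $A'$. Every integer vector $x\in\ker A'$ extends uniquely to a vector of $\ker A$, with integer entries bounded by $3\|x\|_1$. This identifies the two kernels.

All columns of $A'$ have $\ell^1$-norm at most 3. Apart from $n$ special ones, each has at most one nonzero entry. The kernel of $A'$ is spanned by the relations among minimal dependent sets of columns. Consider such a set with more than two elements. Its non-special columns are nonzero and occupy distinct rows, and each of these rows must also be met by a special column. So the set has at most $4n$ elements.

In all cases the set has at most $4n+2$ elements. By Cramer's rule it satisfies a relation with integer coefficients bounded by $3^{4n+1}$. Finally, $3(4n+2)3^{4n+1}\le3^{5n+3}$. \qed

\medskip
2.3. {\em Proof of Theorem \ref{t2}.} Step 1. Take a simplicial triangulation of $M$ with $t\le24^2\Delta(M)$ tetrahedra, and let $K$ be its 2-skeleton. Choose $f:M\to M$ homotopic to the identity and taking the $2t$ triangles of $K$ to nondegenerate geodesic triangles. Let $A_i$ be the area of $f|K$ over the $i$-th tube. Then $\sum A_i\le2\pi t$.

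By the coarea formula there is $r_i\in(R_i-1,R_i)$ such that the concentric tube $T_i$ of radius $r_i$ has two properties. Its boundary is transverse to $f$ on every simplex of $K$, and the curves of $f|K$ on $\partial T_i$ have total length at most $A_i$.

Set $K_i=K\cap f^{-1}(T_i)$ and $\partial K_i=K\cap f^{-1}(\partial T_i)$. Call the components of the intersection of $K_i$ with a triangle {\em pieces}, and the components of its intersection with an edge {\em segments}. The lifts of $T_i$ to $\H^3$ are convex. So each piece is a convex disk which contains at most one segment from each side of its triangle. The group $H_2(K_i,\partial K_i)$ is the kernel of the incidence matrix between pieces and segments.

Let $n_i$ be the number of pieces of $K_i$ that contain three segments. A triangle does not contain two disjoint convex sets each of which meets all three sides. Hence $\sum n_i\le2t$.

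\medskip
Step 2. We claim that $f_*:H_2(K_i,\partial K_i)\to H_2(T_i,\partial T_i)\cong\Z$ is nonzero.

Let $\hat M$ be the covering of $M$ corresponding to the core of $T_i$. It is an open solid torus, and $T_i$ lifts homeomorphically to a tube $\hat T\subset\hat M$. A proper plane that meets the core once is homologous to a locally finite simplicial 2-cycle $z$ in the lifted triangulation. The lift $\hat f$ of $f$ is properly homotopic to the identity. Therefore $\hat f_*z$ has intersection number $\pm1$ with the core.

The set $\hat f^{-1}(\hat T)$ projects homeomorphically to $f^{-1}(T_i)$. So the part of $z$ lying over $\hat T$ defines a class in $H_2(K_i,\partial K_i)$ with nonzero image.

\medskip
Step 3. By Lemma \ref{l1} there is a relative cycle with nonzero image whose coefficients are integers bounded by $3^{5n_i+3}$. Its boundary is a 1-cycle on the flat torus $\partial T_i$, homologous to a nonzero multiple of the meridian. The meridian has length $2\pi\sinh r_i$, so
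$$
e^{R_i-1}\le2\pi\sinh(R_i-1)\le3^{5n_i+3}A_i .
$$
In particular $n_i\ge1$ or $A_i\ge1/10$. Taking logarithms we get
$$
R_i\le6n_i+5+A_i\le11n_i+51A_i .
$$
Summation over $i$ finishes the proof. \qed

\medskip
2.4. Let $0<r<q$ be coprime, let $\theta=r/q=[0;a_1,\dots,a_n]$, and put
$$
S_\theta(m)=\sum_{k=1}^m\saw{k\theta}.
$$

\begin{lem}\label{l2}
For each $0<\epsilon\le1$ there is an integer $m$ with $0\le m\le\epsilon q$ and
$$
|S_\theta(m)|\ge\frac{\epsilon}{64}\sum_{i=1}^na_i-\frac n4 .
$$
\end{lem}

\proof Let $P_i/Q_i$ be the convergents of $\theta$, and let $\delta_i=|Q_i\theta-P_i|$. For $0\le i<n$ the number $Q_i\theta-P_i$ has sign $(-1)^i$, and
$$
Q_i\delta_i\le\frac1{a_{i+1}},\qquad a_{i+1}Q_i=Q_{i+1}-Q_{i-1},\qquad a_{i+1}\delta_i=\delta_{i-1}-\delta_{i+1}. \eqno(2)
$$
Let $I$ consist of the even, or of the odd, indices in $\{0,\dots,n-1\}$, chosen so that $\sum_{i\in I}a_{i+1}$ is at least half of the sum of all partial quotients. Set
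$$
b_i=\lfloor\epsilon a_{i+1}/8\rfloor,\qquad m=\sum_{i\in I}b_iQ_i .
$$
By (2) we have $m\le\epsilon q$. Cut the sum $S_\theta(m)$ into consecutive blocks of lengths $b_iQ_i$, in decreasing order of $i\in I$.

Suppose that the indices in $I$ are even. The $i$-th block is
$$
\sum_{k=1}^{b_iQ_i}\saw{x+k\theta},\qquad x=\sum_{l\in I,\ l>i}b_l\delta_l ,
$$
and $0\le x\le\delta_i$ by (2). Assume that the block is nonempty. Then $b_i\ge1$, so $b_i+1\le a_{i+1}/4$. Write $x+k\theta=kP_i/Q_i+y_k$. We have
$$
0<y_k\le(b_i+1)\delta_i\le\frac1{4Q_i},
$$
and therefore $\saw{x+k\theta}=\{kP_i/Q_i\}-1/2+y_k$. So the block equals $-b_i/2+\sum y_k$, which is at most $-b_i/4$.

If the indices are odd, the same computation for $-\theta$ shows that each block is at least $b_i/4$. In both cases $|S_\theta(m)|\ge\frac14\sum_{i\in I}b_i$, and the lemma follows. \qed

\section{Proof of Theorem \ref{t3}}

3.1. {\bf Notations.} Let $V'$ be the sum of $V$ and a trivial negative definite plane bundle. The fibre of $V'$ has signature zero, and
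$$
D(W):=\sigma(W;V)-2\sigma(W)=\sigma(W;V').
$$
We first express $D(W)$, up to a boundary term, as a sum of bounded contributions of the 4-simplices. In this section cochain complexes are real, finite-dimensional and zero in negative degrees. Cells are closed and oriented.

\begin{dfn}\label{d1}
A {\em system} on a finite regular cell complex $K$ consists of the following data.

(a) A cochain complex $E$, split as a graded vector space into a sum $\bigoplus_\tau E_\tau$ over the cells, with $dE_\tau\subset\bigoplus_{\tau'\supset\tau}E_{\tau'}$. For a subcomplex $L$, the sum $E(L)=\bigoplus_{\tau\subset L}E_\tau$ is then a quotient complex of $E$. We write $E(K,L)$ for the kernel of $E\to E(L)$.

(b) A graded symmetric chain map $\beta:E\otimes E\to C^*(K;\R)$, whose value $\beta_\tau(x,y)$ on a cell $\tau$ depends only on the images of $x$ and $y$ in $E(\tau)$.

We require that for every cell $\tau$ the form $\beta_\tau$ induces perfect pairings
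$$
H^i(E(\tau,\partial\tau))\times H^{\dim\tau-i}(E(\tau))\to\R .
$$
\end{dfn}

For example, let $K$ be a simplicial complex with ordered vertices, and let $V'$ be given by a $G$-valued 1-cocycle on $K$. Then $E=C^*(K;V')$ with the symmetrized cup product is a system. We call it the {\em standard} one.

\medskip
3.2. Step 1. Systems satisfy Poincar\'e--Lefschetz duality.

\begin{lem}\label{l3}
Let $K$ be a PL cell decomposition of a compact oriented $n$-manifold, and let $E$ be a system on $K$. Then evaluation of $\beta$ on $[K]$ gives perfect pairings
$$
H^i(E(K,\partial K))\times H^{n-i}(E(K))\to\R .
$$
\end{lem}

\proof Let $F=\bigoplus E(\tau)$, summed over the cells not contained in $\partial K$, with $E^i(\tau)$ placed in degree $i+n-\dim\tau$. Give $F$ the total differential formed from $d$ and the restrictions to codimension one faces, taken with their incidence signs. There are chain maps
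$$
E\longrightarrow F\longrightarrow E(K,\partial K)^* ,
$$
where the last complex is graded so that functionals on degree $n-i$ have degree $i$. The first map restricts an element to the $n$-cells, oriented by $K$. The second takes $x\in E(\tau)$ to $\pm\beta_\tau(x,\cdot)$. Their composition is the pairing in question.

Filter the first map by the dimension of the cell $\tau'$ that labels the summand $E_{\tau'}$. On the graded pieces it is the tensor product of $E_{\tau'}$ with the inclusion of the fundamental class into the chain complex spanned by the cells $\tau\supset\tau'$, $\tau\not\subset\partial K$. This complex computes the locally finite homology of the open star of $\tau'$ with $\partial K$ removed. That homology is $\R$, in degree $n$. So the first map is a quasi-isomorphism.

Filter the second map by $\dim\tau$. On the graded pieces it consists of the maps $E(\tau)\to E(\tau,\partial\tau)^*$, which are quasi-isomorphisms by Definition \ref{d1}. \qed

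\medskip
For $n=0$ or $4$ let $\sigma(K;E)$ be the signature of the form on $H^{n/2}(E(K,\partial K))$. For $n=5$, Lemma \ref{l3} implies in the usual way that the image of $H^2(E(K))$ in $H^2(E(\partial K))$ is Lagrangian. Thus
$$
\sigma(\partial K;E)=0\qquad(\dim K=5). \eqno(3)
$$

3.3. Step 2. Systems can be extended over a cell at a bounded cost.

\begin{lem}\label{l4}
Let $\tau$ be a cell of dimension $k+1\le5$, and let $E$ be a system on $\partial\tau$. If $k=0$ or $4$, assume that $\sigma(\partial\tau;E)=0$. Then $E$ extends to a system on $\tau$ with $\dim E_\tau\le2\dim E(\partial\tau)$. The extension raises the top degree by at most one.
\end{lem}

\proof Set $B=E(\partial\tau)$, and let $b$ be the form on $B$ obtained by evaluating $\beta$ on $[\partial\tau]$. By Lemma \ref{l3} it is nondegenerate on $H^*(B)$. There is a graded Lagrangian $\Lambda\subset H^*(B)$. Indeed, take everything in degrees below $k/2$ and, for even $k$, a Lagrangian in degree $k/2$. The latter exists because the middle form is skew for $k=2$ and has signature zero for $k=0,4$.

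Represent $\Lambda$ by a space of cocycles, and add an acyclic complex of dimension $2\dim B$ which maps onto $B$. We obtain a surjective chain map $E(\tau)\to B$ which identifies $H^*(E(\tau))$ with $\Lambda$. Let $E_\tau$ be its kernel, and split the map as a map of graded vector spaces.

By the K\"unneth formula, the pull-back of $b$ vanishes on the cocycles of $E(\tau)\otimes E(\tau)$. So it equals $\beta_\tau\circ d$ for some form $\beta_\tau$ of degree $k+1$, which we may symmetrize. The connecting homomorphism identifies $H^*(E_\tau)$ with $H^{*-1}(B)/\Lambda$. Under this identification $\beta_\tau$ becomes the pairing of $H^*(B)/\Lambda$ with $\Lambda$ induced by $b$, and this pairing is perfect. \qed

\medskip
3.4. Step 3. A $G$-valued cocycle $g$ on an ordered $k$-simplex $\tau$ is determined by the point $g|\tau=(g_{01},\dots,g_{k-1,k})\in G^k$.

\begin{prop}\label{p1}
There are a constant $C_0$ and a bounded Borel 4-cocycle $c:G^4\to\Z$ with the following property. Let $W$ have an ordered simplicial triangulation with $t$ tetrahedra in $\partial W$, and let $V$ be given by a cocycle $g$. Then
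$$
\Big|D(W)-\sum_\tau\pm c(g|\tau)\Big|\le C_0\,t . \eqno(4)
$$
The sum is over the 4-simplices, and the sign compares the ordering of $\tau$ with the orientation of $W$.
\end{prop}

\proof By induction on $k\le4$, we choose for each point of $G^k$ a system on the prism $\tau\times[0,1]$ over the $k$-simplex. On $\tau\times0$ it is the standard system. On $\partial\tau\times[0,1]$ it consists of the systems already chosen for the faces.

For $k\le3$ we put zero on $\tau\times1$ and extend over the prism by Lemma \ref{l4}. For $k=0$ this is possible because the fibre of $V'$ has signature zero.

For $k=4$ we put on the cell $\tau\times1$ a vector space in degree 2 with a definite form. Its signature $c$ is chosen so that the total signature on the boundary of the prism is zero. Then we extend by Lemma \ref{l4}.

The dimensions and degrees of all these complexes, and hence also $|c|$, are bounded by universal constants. So each extension is described by boundedly many real numbers subject to semialgebraic conditions. By semialgebraic choice \cite[Chapter 6]{vdD}, all choices can be made semialgebraically in the point of $G^k$. In particular $c$ is a Borel function.

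Given $W$ and $g$, the prisms fit together to form a system $E$ on $W\times[0,1]$. Its signatures on $W\times0$ and $W\times1$, both oriented as $W$, are $D(W)$ and $\sum\pm c(g|\tau)$. The image of
$$
H^2(E(W\times0,\partial W\times0))\oplus H^2(E(W\times1,\partial W\times1))
$$
in $H^2(E(\partial(W\times[0,1])))$ has codimension at most $\dim E(\partial W\times[0,1])\le C_0t$. The two summands are orthogonal. Restricting a form to a subspace changes the signature by at most the codimension. Now (4) follows from (3).

Finally, apply (4) to the boundary of a 5-simplex. There $t=0$ and $D=0$, so $c$ is a cocycle. \qed

\medskip
3.5. Step 4. By Lemma \ref{l6} of the Appendix there is a bounded measurable function $b:G^3\to\R$ with $c=\delta b$ almost everywhere.

Take a simplicial triangulation of $\partial W$ with $t\le24^2\Delta(\partial W)$ tetrahedra, and extend it over $W$. Change the cocycle $g$ by a gauge transformation, that is, by one element of $G$ at each vertex. The vertices of a simplex are distinct. So for almost every gauge transformation the equality $c=\delta b$ holds on all 4-simplices. The interior terms cancel, and therefore
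$$
\Big|\sum_\tau\pm c(g|\tau)\Big|\le t\sup|b| .
$$
Together with (4), this proves Theorem \ref{t3}. \qed

\section{Proof of Theorem \ref{t1}}

4.1. {\bf Notations.} The upper bound is (1), so we prove the lower bound. From now on the constants in $O(\cdot)$ depend only on $N$. Write
$$
M=N(\mu_1,\dots,\mu_h)=N\cup T_1\cup\dots\cup T_h,\qquad\mu_j=p_jv_j+q_jw_j ,
$$
where the $T_j$ are the filling solid tori. We may assume that all the slopes are long. After interchanging $v_j$ with $w_j$ and changing signs if necessary, we have $q_j>|p_j|>0$.

Let $0<r_j<q_j$ be the inverse of $p_j$ modulo $q_j$, and put $\theta_j=r_j/q_j$. The sum of the partial quotients of $p/q\in(0,1)$ does not change when $p$ is replaced by $q-p$ or by its inverse modulo $q$. Hence the partial quotients of $\theta_j$ add up to $\|\mu_j\|$.

For a unitary character $\chi$ on a closed oriented 3-manifold $Y$, let $\rho(Y,\chi)$ be the invariant of Atiyah, Patodi and Singer \cite{APS}. We use three of its properties.

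(i) If $Y=\partial W$ and $\chi$ extends over $W$, then $\rho(Y,\chi)=\sigma(W)-\sigma(W;\chi)$.

(ii) Along a path of characters, $\rho(Y,\chi)$ is continuous where $H^*(Y;\chi)=0$. At an isolated point where $H^*(Y;\chi)\neq0$, it differs from its one-sided limits by at most $\dim H^*(Y;\chi)$. This holds because $\rho$ is, up to a constant, the $\eta$-invariant of an operator with kernel $H^{\rm even}(Y;\chi)$.

(iii) Let $\zeta=e^{2\pi i/q}$, let $L$ be the quotient of $S^3\subset\C^2$ by $\operatorname{diag}(\zeta,\zeta^{\pm p})$, and let $\chi$ take this generator to $\zeta^m$. Then
$$
\rho(L,\chi)=\pm\frac1q\sum_{k=1}^{q-1}\cot\frac{\pi k}q\cot\frac{\pi kp}q\Big(\cos\frac{2\pi mk}q-1\Big). \eqno(5)
$$

We also use a standard cobordism; compare \cite{Wa}.

\begin{lem}\label{l5}
Let $P_0,P_1,P_2$ be compact oriented 3-manifolds with a common oriented boundary, and let $U$ be a local system on their union with an invariant nondegenerate symmetric or hermitian form. Then $U$ extends over a 4-manifold $X$ whose boundary is the disjoint union of $P_0\cup-P_1$, $P_1\cup-P_2$ and $P_2\cup-P_0$. Moreover $|\sigma(X;U)|\le\dim H_1(P_0;U)$.
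\end{lem}

\proof Glue $(P_0\cup-P_1)\times[0,1]$ to $(P_2\cup-P_0)\times[0,1]$ along $P_0\times1$. The classes coming from the two products are carried by $\partial X$, so they lie in the radical of the intersection form. By Mayer--Vietoris they span a subspace of codimension at most $\dim H_1(P_0;U)$. \qed

\medskip
4.2. Step 1. We use Thurston's Dehn filling theorem \cite{Th,NZ} in the following form. There is $R=R(N)\ge2$ such that, for any vectors $(x_j,y_j)\in\R^2$ of length at least $R$, there are a representation $\alpha:\pi_1(N)\to G$ and homomorphisms $u_j:H_1(\partial_jN)\to\C$ with the following properties. The restriction of $\alpha$ to $\pi_1(\partial_jN)$ is conjugate to $g\mapsto(z\mapsto e^{u_j(g)}z)$, and
$$
x_ju_j(v_j)+y_ju_j(w_j)=2\pi i,\qquad|u_j(v_j)|<1 .
$$

Choose integers $1\le m_j\le q_j/R$ and take $(x_j,y_j)=(p_j/m_j,q_j/m_j)$. Then
$$
u_j(\mu_j)=2\pi i\,m_j . \eqno(6)
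$$
So $\alpha$ kills every $\mu_j$ and defines a flat $G$-bundle $V$ over $M$.

Let $\chi_j=\exp(i\Im u_j)$. By (6) it is a character of $H_1(T_j)$. The holonomy of $V$ over $T_j$ is a screw motion. Thus $V|T_j$ is the orthogonal sum of two flat plane bundles. One is positive definite and is the real form of $\chi_j$. The other has signature $(1,1)$ and is the sum of two flat null lines.

\medskip
4.3. Step 2. We now separate the tubes from the thick part. To do this we need a cheap substitute for $T_j$ carrying the same holonomy on its boundary. Such a substitute exists if we treat $q_j$ copies of $T_j$ together.

Drop the index $j$ for a moment. The map $\kappa:H_1(\partial T)\to H_1(T)=\Z$ is given by $\kappa(v)=q$, $\kappa(w)=-p$. Let $Z$ be the product of a circle and a sphere with $q$ holes, and let $s_1,\dots,s_q$ be the boundary curves of this sphere. Identify each boundary torus of $Z$ with $\partial T$ so that the fibre is $v$ and
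$$
s_1=\dots=s_{q-1}=w,\qquad s_q=w+pv .
$$
Since $\sum\kappa(s_i)=-pq+pq=0$, the homomorphism $\kappa$ extends to $H_1(Z)$. Therefore $V$ and $\chi$ extend over $Z$.

The manifold $Z$ is a union of $q-2$ copies of the product of a circle and a pair of pants, together with $|p|<q$ collars each realizing one Dehn twist. Hence it has a triangulation with $O(q)$ tetrahedra which agrees on every boundary torus with a fixed triangulation of $N$.

Let $Y$ be the closed manifold obtained by gluing $q$ copies of $T$ to $Z$. Since $\Omega_3(S^1)=0$, it bounds a 4-manifold $W_Y$ over which $\kappa$ extends. The splitting of $V$ from Step 1 extends over $W_Y$ as well. The indefinite summand contributes nothing to the signature, because changing the sign on one null line negates its form. So by (i),
$$
D(W_Y)=2\sigma(W_Y;\chi)-2\sigma(W_Y)=-2\rho(Y,\chi). \eqno(7)
$$

Restore the index and put $k=q_1\cdots q_h$. Let $M'$ be obtained from $k$ copies of $N$ by attaching $k/q_j$ copies of $Z_j$ for each $j$. Then $\Delta(M')=O(k)$.

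Apply Lemma \ref{l5}, where $P_0$ is the union of the $k$ copies of $N$, $P_1$ is the union of the solid tori, and $P_2$ is the union of the copies of the $Z_j$. We get a 4-manifold $X$ with $D(X)=O(k)$. Up to orientations, its boundary consists of $M'$, $k$ copies of $M$, and $k/q_j$ copies of each $Y_j$. Cap off the copies of $Y_j$ by copies of $W_{Y_j}$, and apply Theorem \ref{t3} to the result. By (7) and Novikov additivity, after division by $k$ we obtain
$$
\Big|\sum_{j=1}^h\pm\frac{\rho(Y_j,\chi_j)}{q_j}\Big|=O(\Delta(M)). \eqno(8)
$$

4.4. Step 3. It remains to compute the contribution of one tube. We drop the index again.

\begin{prop}\label{p2}
$\rho(Y,\chi)=\pm4q\,S_\theta(m)+O(q)$.
\end{prop}

\proof (a) {\em Passing to a character of finite order.} Let $\lambda_0:H_1(\partial T)\to\R$ be the homomorphism with $\lambda_0(v)=0$ and $\lambda_0(w)=2\pi m/q$. Put
$$
\lambda_s=(1-s)\lambda_0+s\Im u,\qquad0\le s\le1 .
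$$
By (6) we have $\lambda_s(\mu)=2\pi m$ for all $s$. So $\psi_s=\exp(i\lambda_s)$ is a character of $H_1(T)$, and through $\kappa$ it is a character on $Y$. We have $\psi_1=\chi$.

If $\Im u(v)=0$, the path $\psi_s$ is constant. Otherwise $0<|\lambda_s(v)|<1$ for $s>0$, so $\psi_s(v)\ne1$. In that case the twisted cohomology groups of $Z$, $T$ and $\partial T$ vanish, and $H^*(Y;\psi_s)=0$. For $s=0$, Mayer--Vietoris gives $\dim H^*(Y;\psi_0)=O(q)$. By (i), applied to $W_Y$, the number $\rho(Y,\psi_s)$ is always an integer. Hence (ii) gives
$$
\rho(Y,\chi)=\rho(Y,\psi_0)+O(q).
$$

(b) {\em Passing to a lens space.} The character $\psi_0$ extends over the solid torus $T^0$ with meridian $v$. Apply Lemma \ref{l5} with $P_0$ equal to $q$ copies of $T$, $P_1=Z$, and $P_2$ equal to $q$ copies of $T^0$. The three closed manifolds are $Y$, a connected sum of copies of $S^1\times S^2$, and $q$ copies of the lens space $L=T\cup T^0$. The connected sum bounds a 1-handlebody over which $\psi_0$ extends, so its $\rho$-invariant is zero. By (i),
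$$
\rho(Y,\psi_0)=\pm q\,\rho(L,\psi_0)+O(q).
$$

(c) {\em The lens space.} In the quotient of $S^3$ by $\operatorname{diag}(\zeta,\zeta^{-p})$, the lattice of the Heegaard torus is generated by $v=(0,1)$ and $w=(1/q,-p/q)$. The two meridians are $v$ and $(1,0)=pv+qw$. So this quotient is $L$, and the given generator is $w$. Since $\psi_0(w)=\zeta^m$, formula (5) applies.

Let $F(m)$ be the expression in (5), taken with the plus sign. We use the identity
$$
\cot x\,\big(\cos2mx-\cos2(m-1)x\big)=-\sin2mx-\sin2(m-1)x
$$
and Eisenstein's formula
$$
\sum_{k=1}^{q-1}\cot\frac{\pi kp}q\,\sin\frac{2\pi mk}q=-2q\saw{m\theta}.
$$
Together they give $F(m)-F(m-1)=2\saw{m\theta}+2\saw{(m-1)\theta}$. Since $F(0)=0$, we get
$$
F(m)=4S_\theta(m)-2\saw{m\theta}.
$$
Combining (a), (b) and (c) proves the proposition. \qed

\medskip
4.5. Step 4. Fix $j$, and take $m_l=1$ for all $l\ne j$. Since $|S_{\theta_l}(1)|\le1/2$, Proposition \ref{p2} and (8) show that
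$$
|S_{\theta_j}(m)|=O(\Delta(M))\qquad\text{for all }0\le m\le q_j/R .
$$
The continued fraction of $\theta_j$ has length $O(\log q_j)$. So Lemma \ref{l2}, with $\epsilon=1/R$, gives
$$
\|\mu_j\|=O(\Delta(M)+\log q_j). \eqno(9)
$$

When the slopes are long, $M$ is hyperbolic and the cores of the $T_j$ are geodesics. They have disjoint embedded tubes, of radii $R_j\ge2$, whose boundaries are close to fixed cross-sections of the cusps of $N$ as marked flat tori \cite{Th,BP}. Comparing the lengths of the meridian on the two tori gives $q_j=O(\sinh R_j)$. By Theorem \ref{t2} we have $\log q_j=O(\Delta(M))$.

Thus (9) becomes $\|\mu_j\|=O(\Delta(M))$. Summation over $j$ completes the proof of Theorem \ref{t1}. \qed

\medskip
4.6. {\em Proof of Corollary \ref{c2}.} Suppose that the statement fails. Then there is a sequence of distinct manifolds $M_i$ of volume at most $V_0$ along which the ratio of $\Delta(M_i)$ to $1+\sum\tw(\gamma)$ tends to $0$ or to $\infty$. By the J\o rgensen--Thurston theorem \cite{Th,BP} we may pass to a subsequence such that the $M_i$ are fillings of one manifold $N$, all the slopes tend to infinity, and the $M_i$ converge geometrically to the interior of $N$.

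The boundaries of the Margulis tubes about the cores converge to cusp cross-sections. So their shortest bases range over a finite set, and $\tw=\|\mu_j\|+O(1)$ for the $j$-th core. The other short geodesics converge to closed geodesics of $N$. Hence their number and their values of $\tw$ are bounded. This contradicts Theorem \ref{t1}. \qed

\begin{rem}
The same method gives another proof of the lower bound of \cite{LP2} for lens spaces. A multiple of $(L,\chi)$ bounds, so Theorem \ref{t3} gives $|\rho(L,\chi)|\le C\Delta(L)$ for every $\chi$. Now apply part (c) of the proof of Proposition \ref{p2} and Lemma \ref{l2} with $\epsilon=1$. The elementary bound $\log|H_1(L)|\le C\Delta(L)$ takes the place of Theorem \ref{t2}.
\end{rem}

\section{Appendix}

The following lemma says that the continuous bounded cohomology of $PSL(2,\C)$ vanishes in degree 4. It is a case of a theorem of Bucher and Savini \cite{BS}. The first step of the proof is a method of Bloch \cite{Bl}, later extended by Monod to all semisimple groups. The last is a doubling argument of the kind used by Bucher and Savini.

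\begin{lem}\label{l6}
Every bounded measurable real 4-cocycle on $G$ is almost everywhere the coboundary of a bounded measurable cochain.
\end{lem}

\proof Let $X=\C P^1$. The complex of essentially bounded cochains on $G$ and the complex of alternating $G$-invariant elements of $L^\infty(X^{q+1})$ have the same cohomology \cite[\S7.5]{Mo}. So let $c$ be a bounded alternating invariant cocycle on $X^5$.

\medskip
Step 1: $c$ has a measurable primitive. We use Moore's measurable cohomology \cite{Mr}, which agrees with continuous cohomology for real coefficients \cite{AM}. The spaces $L^0(X^{q+1})$ of measurable functions form a resolution of $\R$. Hence there is a spectral sequence with $E_1^{p,q}=H^p(G;L^0(X^{q+1}))$ converging to $H^{p+q}(G;\R)$.

By Shapiro's lemma, $E_1^{p,0}$ and $E_1^{p,1}$ are the cohomology groups of the Borel subgroup and of $\C^*$. Both vanish for $p\ge2$. The group $G$ acts simply transitively on distinct triples, so $E_1^{p,q}=0$ for $p\ge1$, $q\ge2$. Thus no higher differential reaches $E_2^{0,4}$. Since $\dim\H^3=3$, van Est's theorem gives $H^4(G;\R)=0$, and therefore $E_2^{0,4}=0$.

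So $c=\delta F$, where $F$ is measurable and invariant. We may take $F$ to be alternating. Regarding it as a function of the cross-ratio, we have for almost all $x,y$
$$
\Big|F(x)-F(y)+F\Big(\frac yx\Big)-F\Big(\frac{1-y}{1-x}\Big)+F\Big(\frac{1-y^{-1}}{1-x^{-1}}\Big)\Big|\le\|c\|_\infty . \eqno(10)
$$

Step 2: $F$ is locally essentially bounded on $\C\setminus\{0,1\}$. Let $x$ and $y$ range over small disjoint closed disks in this set. The last four arguments in (10) are M\"obius functions of $y$, with bounded values and with derivatives bounded away from zero. For large $B$, the set $\{|F|>B\}$ meets a given compact set in small measure. So for every $x$ there is a set of $y$ of positive measure on which the last four terms are all bounded by $B$. Hence $|F(x)|\le4B+\|c\|_\infty$ for almost every $x$ in the disk.

\medskip
Step 3: $F$ is essentially bounded near $1$. Put $\phi(s)=F(e^s)$, and write $\approx$ for equality up to a uniformly bounded error. Take $x=e^s$ and $y=e^{s+s'}$, where $s$ is small and $|s'/s-1|\le1/2$. The last two arguments in (10) then stay in a compact subset of $\C\setminus\{0,1\}$. By Step 2,
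$$
\phi(s)+\phi(s')\approx\phi(s+s')
$$
for almost all such $s,s'$. Applying this five times, for almost all small $s$ and almost all $a,a'$ with $|a|,|a'|\le|s|/20$, we get
$$
\phi(4s)\approx\phi(2s+2a)+\phi(2s-2a)\approx\sum_{\pm,\pm}\phi(s\pm a\pm a')\approx2\phi(2s).
$$
Thus $|\phi(s)|\le\frac12|\phi(2s)|+B'$ for almost all small $s$, with $B'$ independent of $s$. By Step 2 the function $\phi$ is essentially bounded on each small annulus about $0$. Iterating the inequality, we see that it is essentially bounded near $0$.

Since $F$ is alternating, it is then essentially bounded near $0$ and $\infty$ as well. So $F\in L^\infty$, and the lemma follows. \qed

\end{document}
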